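\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title{Momentum Accelerates the Subgradient Method\\ in Finite Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
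\noindent
We consider the minimization of a convex $L$-Lipschitz function over a closed convex subset of $\bbR^d$, starting within distance $R$ of a solution. We give a randomized heavy-ball version of the subgradient method whose last iterate has expected error $O(LR\sqrt d\,\log n/n)$ after $n$ subgradient queries. It stores two vectors and uses no function values. Without momentum, no sequence of nonnegative stepsizes improves on the order $LR/\sqrt n$, even in the plane. It follows that accuracy $\epsilon$ can be reached with $\widetilde O(\sqrt d\,LR/\epsilon)$ queries and $\widetilde O(d)$ bits, so the subgradient method is not Pareto-optimal in the memory--query tradeoff of Woodworth and Srebro. The bound also holds for stochastic objectives whose components share a minimizer. There it is minimax optimal among all algorithms, up to the logarithm. The proof charges the discretization error to an expansion of volume in $\bbR^{2d}$.
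\end{abstract}

\section{Introduction}

The subgradient method (sGM) \cite{Shor} minimizes a convex $L$-Lipschitz function $f:\bbR^d\to\bbR$ over a closed convex set $\cX$ by iterating
\begin{equation}\label{eq:sgm}
x_{k+1}=\Pi_\cX(x_k-\eta_k g_k),\qquad g_k\in\partial f(x_k).
\end{equation}
Suppose it starts within distance $R$ of a minimizer and uses a constant stepsize $\eta$. The best of its first $n$ iterates then has error at most
\begin{equation}\label{eq:classical}
\frac{R^2}{2\eta n}+\frac{\eta L^2}{2}.
\end{equation}
The second term does not decay with $n$. It forces small steps and gives the rate $LR/\sqrt n$. No first-order algorithm has a better rate when $d\gtrsim n$ \cite{NY,BGP}, but this lower bound does not cover runs much longer than the dimension.

Beretta, Cesari, Colomboni and Paudice \cite{BCCP} recently determined what finite dimension gives to the last iterate of sGM. With the best constant stepsize, its worst-case error has order $LR\sqrt{\min\{d,\log n\}/n}$. A fixed dimension therefore removes a logarithmic factor. This raises a larger question: can a method as simple as sGM use finite dimension to remove the square root?

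Cutting-plane methods do converge geometrically in fixed dimension, but they store about $d^2$ numbers, whereas sGM stores $d$. Woodworth and Srebro \cite{WS} asked which tradeoffs between memory and queries are possible, and in particular whether these two classical methods can be improved. To our knowledge, an improvement on sGM with linear memory was known only for accuracies exponentially small in $d$ \cite{BZJ2}. For the closely related feasibility problem, Blanchard \cite{Bla} proved that sGM is essentially Pareto-optimal.

\paragraph{Contributions.}
We add momentum to sGM, in the form of iterate averaging, and multiply each step by a random scalar of order one. For every base stepsize $\eta$, the last iterate of the resulting method has expected error at most a universal constant times
\begin{equation}\label{eq:intro}
\frac{R^2}{\eta n}+\eta L^2\cdot\frac{d\log^2 n}{n}
\end{equation}
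(Theorem~\ref{thm:upper}). Unlike in \eqref{eq:classical}, the second term now vanishes as $n$ grows. Tuning $\eta$ gives the rate $LR\sqrt d\log n/n$. This beats $LR/\sqrt n$ once $n\gg d\log^2 n$, which up to logarithms is the whole range in which any algorithm can do so. We complement the bound in three ways.
\begin{enumerate}[label=(\roman*)]
\item The method can be run in finite precision. It needs polynomially fewer queries than sGM with the same order of memory (Theorem~\ref{thm:memory}).
\item Stepsizes alone cannot give this gain. In dimension two, sGM has error of order at least $LR/\sqrt n$, even if its stepsizes are chosen with full knowledge of the objective (Theorem~\ref{thm:sgm}).
\item The bound \eqref{eq:intro} holds for stochastic objectives under interpolation. In that setting no algorithm, whatever its memory, improves on the tuned rate by more than a logarithm when $n\ge d$ (Theorem~\ref{thm:lower}).
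\end{enumerate}

\section{Related work}

\paragraph{Last iterate and stepsize design.}
Dimension-free last-iterate bounds for sGM and its stochastic version appear in \cite{SZ,HLPR,JNN,ZG,KoSh}. Koren and Segal \cite{KS} raised the question of fixed dimension, which is treated for exact subgradients in \cite{BCCP} and for noisy ones in \cite{BCCP2}. For convex Lipschitz objectives, these results concern the factor multiplying $1/\sqrt n$. For smooth objectives, stepsizes alone do improve the exponent \cite{AP,YL}.

\paragraph{Memory-constrained optimization.}
Write $\kappa=LR/\epsilon$. Accuracy $\epsilon$ is reached by sGM with $O(\kappa^2)$ queries and $O(d\log\kappa)$ bits, and by the center-of-mass method with $O(d\log\kappa)$ queries and $O(d^2\log^2\kappa)$ bits \cite{WS}. At high accuracy, a nearly linear number of queries requires superlinear \cite{MSSV}, and in fact nearly quadratic \cite{BZJ1,CP}, memory. Recursive cutting planes \cite{BZJ2} improve on sGM with linear memory when $\kappa\ge d^{\Omega(d)}$. The lower bound of \cite{Bla} concerns separation oracles and includes randomized algorithms. Theorem~\ref{thm:memory} shows that its analogue for subgradient oracles is false. Randomized smoothing \cite{DBW} reduces the number of parallel rounds to $O(d^{1/4}\kappa)$, but still uses order $\kappa^2$ subgradients.

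\paragraph{Origins of the ingredients.}
Querying subgradients at a running average of the iterates is the device of \cite{NS,Cut}, where it gives the rate $1/\sqrt n$. Combining such an average with a Poisson clock is the continuized scheme of Even et al.\ \cite{Even} for smooth objectives. Exponentially distributed steps are used for nonsmooth problems in \cite{ZC}. Dimension-dependent acceleration of stochastic gradient methods is known for least squares \cite{JKKNS,VF}. Our stepsize rule is inspired by velocity-jump samplers, which preserve a Gibbs measure by changing the velocity along the gradient \cite{BVD,MRZ}. Lemma~\ref{lem:volume} is a fluctuation inequality in the spirit of Jarzynski's identity \cite{Jar}. What we add is the stepsize rule itself and the use of such an inequality to bound the accumulated error of a subgradient method. No mixing estimate is needed.

\section{Problem Setting and Results}

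\subsection{Assumptions}

\paragraph{Notation.}
Norms, distances and the projection $\Pi_\cX$ are Euclidean, and logarithms are natural. The symbols $\lesssim$ and $O(\cdot)$ hide universal constants, and $\widetilde O(\cdot)$ also hides logarithms.

\begin{assumption}[Convexity and Lipschitz continuity]\label{ass:f}
The objective is $f=\E[f_\xi]$, where $f$ is finite and each $f_\xi:\bbR^d\to\bbR$ is convex and $L$-Lipschitz. When queried at $x\in\bbR^d$, the oracle draws an independent copy of $\xi$ and returns $g(x,\xi)\in\partial f_\xi(x)$. The map $g$ is jointly measurable.
\end{assumption}

\begin{assumption}[Feasible set and common minimizer]\label{ass:x}
The set $\cX\subseteq\bbR^d$ is closed and convex, and some $x_\star\in\cX$ minimizes every $f_\xi$ over $\cX$.
\end{assumption}

The main case is that of an \emph{exact oracle}, where $\xi$ is constant. Assumption~\ref{ass:x} then only asks that a minimizer exist, and the setting is that of \cite{BCCP}. For random $\xi$, it is the usual interpolation condition.

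\paragraph{Minimax error.}
For $x\in\cX$, let $\Delta(x)=f(x)-f(x_\star)$. An algorithm is given $\cX$ and a starting point $\bar x\in\cX$. We write $\Delta_\star(d,L,n,R)$ for the infimum, over all randomized algorithms making at most $n$ queries, of the worst expected error under Assumptions~\ref{ass:f} and~\ref{ass:x} with $\norm{\bar x-x_\star}\le R$.

\paragraph{Memory.}
We use the randomized form of the model of \cite{WS}. An \emph{$M$-bit algorithm} keeps only a string of $M$ bits from one round to the next. In each round it draws a fresh random seed. From the string and the seed it computes either its output or a query. After a query, it computes the next string from the current string, the seed and the answer. These maps may depend on $d,L,R,\epsilon,\bar x$ and $\cX$.

\subsection{The Method}

The constraint is handled by an exact penalty. Let $\nu(x)=(x-\Pi_\cX(x))/\dist(x,\cX)$ for $x\notin\cX$, let $\nu(x)=0$ for $x\in\cX$, and put
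\[
G(x,\xi)=g(x,\xi)+L\,\nu(x),\qquad\text{so that}\quad\norm{G(x,\xi)}\le 2L.
\]
Given a budget $n\ge2$ and a base stepsize $\eta>0$, define
\begin{equation}\label{eq:params}
\ell=\log(en),\quad \sigma=16\,\eta L\sqrt\ell,\quad T=1+\frac n2,\quad
\psi(u)=e^{-u^2/2}+\frac{\sech u}{n},\quad V=-\log\psi .
\end{equation}
Let $s_1<\dots<s_N$ be the points of a unit-rate Poisson process on $(1,T)$, conditioned on $N\le n$. They can be generated one at a time once $N$ is drawn. Set $s_0=1$ and $s_{N+1}=T$. Draw $x_0$ and $z_0$ independently from $\mathcal N(\bar x,\sigma^2I)$. For $k=1,\dots,N$, compute
\begin{align}
x_k&=z_{k-1}+(s_{k-1}/s_k)^2\,(x_{k-1}-z_{k-1}),\label{eq:x}\\
z_k&=z_{k-1}-\eta\,\theta_k\,G_k,\qquad G_k=G(x_k,\xi_k).\label{eq:z}
\end{align}
To obtain the multiplier $\theta_k\ge0$, draw an independent exponential variable $\zeta_k$ of mean one and solve the scalar equation
\begin{equation}\label{eq:theta}
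\theta_k+V(u_k-a_k\theta_k)-V(u_k)=\zeta_k,\qquad
a_k=\frac{\eta\norm{G_k}}{\sigma},\quad
u_k=\frac{\ip{G_k}{z_{k-1}-x_k}}{\sigma\norm{G_k}},
\end{equation}
with $u_k=0$ if $G_k=0$. By Lemma~\ref{lem:step} below, the solution is unique and lies in $[\frac23\zeta_k,2\zeta_k]$. The output is the projected last iterate $\hat x=\Pi_\cX(x_{N+1})$, where $x_{N+1}$ is given by \eqref{eq:x}.

Each iteration uses one subgradient, one projection, $O(d)$ arithmetic operations and one monotone scalar equation. Query points may lie outside $\cX$. With $\gamma_k=1-(s_{k-1}/s_k)^2$, eliminating $z$ gives the heavy-ball form
\[
x_{k+1}=x_k-\gamma_{k+1}\eta\theta_kG_k+\frac{\gamma_{k+1}(1-\gamma_k)}{\gamma_k}\,(x_k-x_{k-1}).
\]

\subsection{Results}

Our main result bounds the last-iterate error for every base stepsize.

\begin{theorem}\label{thm:upper}
Under Assumptions~\ref{ass:f} and~\ref{ass:x}, for all $d\ge1$, $n\ge2$ and $\eta>0$, the method \eqref{eq:params}--\eqref{eq:theta} makes at most $n$ queries and satisfies
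\begin{equation}\label{eq:main}
\E\,\Delta(\hat x)\le\frac{9\norm{\bar x-x_\star}^2}{\eta n}+10240\,\eta L^2\cdot\frac{d\log^2(en)}{n}.
\end{equation}
In particular, if $\norm{\bar x-x_\star}\le R$ and $\eta=R/(32L\sqrt d\log(en))$, then
\begin{equation}\label{eq:tuned}
\E\,\Delta(\hat x)\le 608\,LR\,\frac{\sqrt d\,\log(en)}{n}.
\end{equation}
\end{theorem}

We have not optimized the constants. Up to a logarithm, the tuned stepsize is the classical one with $d$ in place of $n$. In fixed dimension no tuning is needed for the exponent, since every fixed $\eta$ gives error $O(\log^2n/n)$.

The method also tolerates rounding, which gives a statement about bits.

\begin{theorem}\label{thm:memory}
Let $\kappa=LR/\epsilon\ge2$. There is a randomized algorithm with
\[
O\big(d\log(d\kappa)\big)\ \text{bits of memory}\qquad\text{and}\qquad O\big(\sqrt d\,\kappa\log(d\kappa)\big)\ \text{queries}
\]
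with the following guarantee. Under Assumptions~\ref{ass:f} and~\ref{ass:x} with $\norm{\bar x-x_\star}\le R$, it returns $\hat x\in\cX$ such that $\Delta(\hat x)\le\epsilon$ with probability at least $2/3$.
\end{theorem}

For $d=\kappa^c$ with any fixed $0<c<2$, this is $O(\kappa^{1+c/2}\log\kappa)$ queries in place of $\kappa^2$, with the same $O(d\log\kappa)$ bits as sGM. For $d\gtrsim\kappa^2$, no improvement is possible even with unlimited memory \cite{NY,BGP}.

We next give two lower bounds. The first shows that the form of the update \eqref{eq:sgm} has to change.

\begin{theorem}\label{thm:sgm}
For all $d\ge2$, $n\ge1$ and $L,R>0$, there is an instance with an exact oracle, $\cX=\bbR^d$ and $\norm{\bar x-x_\star}=R$ such that the following holds. For every choice of $\eta_1,\dots,\eta_n\ge0$, the iterates \eqref{eq:sgm} started at $x_1=\bar x$ satisfy
\[
\min_{1\le k\le n+1}\Delta(x_k)\ge\frac{LR}{21\sqrt n}.
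\]
\end{theorem}

The instance does not depend on the stepsizes. The bound therefore covers Polyak steps, line searches and random stepsizes.

The second lower bound applies to every algorithm and matches \eqref{eq:tuned} up to the logarithm.

\begin{theorem}\label{thm:lower}
For all $d\ge1$, $n\ge2$ and $L,R>0$,
\[
\frac14\,LR\,\frac{\sqrt{\min\{d,n\}}}{n}\le\Delta_\star(d,L,n,R)\le608\,LR\,\frac{\sqrt{\min\{d,n\}}}{n}\,\log(en).
\]
\end{theorem}

The hard instances in Theorem~\ref{thm:lower} are stochastic. We do not claim that \eqref{eq:tuned} is optimal among linear-memory methods when the oracle is exact.

\section{Upper Bound}\label{sec:upper}

The classical analysis pays $\eta^2\norm{g_k}^2/2$ at every step. We show that, for the multipliers \eqref{eq:theta}, the corresponding total cost is essentially $\sigma^2\,\E\Sigma$, where $\Sigma$ measures a logarithmic expansion of volume. The pair $(x,z)$ lives in $\bbR^{2d}$, so the total expansion is of order $d\log n$ rather than $n$. This section states three lemmas and deduces the theorem from them. The lemmas are proved in Appendix~\ref{app}.

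The first lemma describes one step along the subgradient.

\begin{lemma}\label{lem:step}
Let $0\le a\le1/(8\sqrt\ell)$ and let $\zeta$ be exponential with mean one. Then $a|V'|\le1/2$ on $\bbR$. For every $u\in\bbR$, the equation $\theta+V(u-a\theta)-V(u)=\zeta$ has a unique solution $\theta\ge0$, and $\frac23\zeta\le\theta\le2\zeta$. Moreover, with $u^+=u-a\theta$:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item\label{it:volume} for every Borel function $\phi:\bbR\to[0,\infty]$,
\[
\int_\bbR\E\big[e^{V(u^+)-V(u)}\phi(u^+)\big]\,du=\int_\bbR\big(1-aV'(u)\big)\phi(u)\,du;
\]
\item\label{it:energy} for every $u\in\bbR$,
\[
au+\tfrac12\,\E\big[(u^+)^2-u^2\big]\le aV'(u)+\E\big[V(u^+)-V(u)\big]+\frac1{16n}.
\]
\end{enumerate}
\end{lemma}

It applies to every step of the method, because $a_k\le2\eta L/\sigma=1/(8\sqrt\ell)$.

From now on, the query times form an \emph{unconditioned} unit-rate Poisson process on $(1,T)$. We restore the conditioning at the end. For $s_k\le s<s_{k+1}$, and for $s=T$ with $k=N$, put
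\[
z(s)=z_k,\qquad x(s)=z_k+(s_k/s)^2(x_k-z_k),\qquad Y(s)=(x(s),z(s)).
\]
The path $x(\cdot)$ is continuous, and $x(s_k)=x_k$. Between queries it solves $\dot x=\frac2s(z-x)$. Hence
\begin{equation}\label{eq:average}
x(s)=\frac{1}{s^2}\,x_0+\frac1{s^2}\int_1^s2r\,z(r)\,dr,
\end{equation}
which is a convex combination with deterministic weights.

For a state $(x,z)$ and a sample $\xi$, define $a$ and $u$ from $G(x,\xi)$ as in \eqref{eq:theta}, and let
\[
b(x,z)=\E_\xi\big[aV'(u)\big]\in[-\tfrac12,\tfrac12].
\]
Let $D(x)=f(x)+L\dist(x,\cX)-f(x_\star)$. Since $f$ is $L$-Lipschitz,
\begin{equation}\label{eq:D}
0\le\Delta(\Pi_\cX(x))\le D(x)\le2L\norm{x-x_\star}.
\end{equation}
The analysis tracks the two processes
\begin{align*}
\Phi_s&=\frac{\eta s}{2}\,D(x(s))+\frac12\norm{z(s)-x_\star}^2,\\
\Sigma_s&=\int_1^sb(Y(r))\,dr+\sum_{1\le k\le N:\ s_k\le s}\big[V(u_k-a_k\theta_k)-V(u_k)\big].
\end{align*}
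By Lemma~\ref{lem:step}, we have $\norm{z(s)-z_0}\le4\eta L\sum_{k\le N}\zeta_k$ and $|\Sigma_s|\le T+\sum_{k\le N}\zeta_k$. Together with \eqref{eq:average}, this shows that $\sup_s\Phi_s$ and $\sup_s|\Sigma_s|$ have finite moments of all orders.

The second lemma uses convexity and does not involve the dimension.

\begin{lemma}\label{lem:potential}
For $1\le r\le s\le T$,
\[
\E[\Phi_s-\Phi_r]\le\sigma^2\,\E[\Sigma_s-\Sigma_r]+\frac{\sigma^2(s-r)}{16n}.
\]
\end{lemma}

The third lemma uses the dimension and does not involve convexity. Define a measure $\mu_s$ on $\bbR^{2d}$ by $\mu_s(\phi)=\E[e^{\Sigma_s}\phi(Y(s))]$, and let $\lambda$ be Lebesgue measure on $\bbR^{2d}$.

\begin{lemma}\label{lem:volume}
Let $1\le r\le s\le T$ and $C>0$. If $\mu_r\le Cr^{2d}\lambda$, then $\mu_s\le Cs^{2d}\lambda$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:upper}}

Write $R_0=\norm{\bar x-x_\star}$ and $Q=\sup_{1\le s\le T}\E\Phi_s<\infty$. Since $D\ge0$, we have $\E\norm{z(s)-x_\star}^2\le2Q$. The points $x_0$ and $z_0$ have the same law, so \eqref{eq:average} and Jensen's inequality also give $\E\norm{x(s)-x_\star}^2\le2Q$.

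The initial state is Gaussian and $\Sigma_1=0$, so $\mu_1\le(2\pi\sigma^2)^{-d}\lambda$. Consider the test function
\[
\phi(x,z)=\exp\Big(-\frac{\norm{x-x_\star}^2+\norm{z-x_\star}^2}{8\sigma^2}\Big),\qquad\lambda(\phi)=(8\pi\sigma^2)^d.
\]
Lemma~\ref{lem:volume} gives $\E[e^{\Sigma_s}\phi(Y(s))]\le(2s)^{2d}$. We take logarithms, apply Jensen's inequality, and use $2s\le n+2\le en$. This yields
\begin{equation}\label{eq:sigma}
\sigma^2\,\E\Sigma_s\le\frac18\,\E\big[\norm{x(s)-x_\star}^2+\norm{z(s)-x_\star}^2\big]+2\sigma^2d\ell\le\frac Q2+2\sigma^2d\ell.
\end{equation}

Next, $\E\norm{x_0-x_\star}^2=\E\norm{z_0-x_\star}^2=R_0^2+\sigma^2d$. By \eqref{eq:D} and $\eta L\le\sigma/16$,
\[
\E\Phi_1\le\eta L\sqrt{R_0^2+\sigma^2d}+\tfrac12(R_0^2+\sigma^2d)\le\tfrac9{16}(R_0^2+\sigma^2d).
\]
Insert this and \eqref{eq:sigma} into Lemma~\ref{lem:potential} with $r=1$, and take the supremum over $s$:
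\begin{equation}\label{eq:Q}
Q\le\frac9{16}(R_0^2+\sigma^2d)+\frac Q2+2\sigma^2d\ell+\frac{\sigma^2}{32}.
\end{equation}
Since $\ell\ge\log(2e)>19/16$, we obtain $Q\le\frac98R_0^2+5\sigma^2d\ell$. By \eqref{eq:D} and the definition of $\Phi_T$,
\[
\E\,\Delta\big(\Pi_\cX(x(T))\big)\le\frac{2Q}{\eta T}\le\frac{4Q}{\eta n}.
\]
Finally, $\E N=n/2$, so $\Prob(N\le n)\ge1/2$. The error is nonnegative, so conditioning on $N\le n$ at most doubles its expectation. Therefore
\[
\E\,\Delta(\hat x)\le\frac{9R_0^2+40\sigma^2d\ell}{\eta n}.
\]
Substituting $\sigma^2=256\eta^2L^2\ell$ proves \eqref{eq:main}. The stated choice of $\eta$ gives \eqref{eq:tuned}, because $9\cdot32+10240/32=608$.\qed

\section{Lower Bounds}

\subsection{Proof of Theorem~\ref{thm:sgm}}

It suffices to treat $d=2$, since the objective can ignore further coordinates. Let $\delta=1/\sqrt{12n}$ and
\[
f(p,y)=\frac L3\max\big\{|y|+\delta p,\ 2|y|-2\delta p\big\},\qquad\bar x=(R,0).
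\]
This function is convex and $L$-Lipschitz. It is nonnegative, because twice the first entry of the maximum plus the second equals $4|y|$. Hence $x_\star=0$ is a minimizer and $\Delta=f$.

Let $\operatorname{sgn}y=1$ for $y\ge0$ and $\operatorname{sgn}y=-1$ otherwise. The first entry attains the maximum exactly when $|y|\le3\delta p$, so a valid oracle is
\[
g(p,y)=\frac L3\cdot\begin{cases}(\delta,\ \operatorname{sgn}y)&\text{if }|y|\le3\delta p,\\(-2\delta,\ 2\operatorname{sgn}y)&\text{otherwise.}\end{cases}
\]
We track $\Psi(p,y)=p+\delta|y|$. Consider a step from $(p,y)$ to $(p^+,y^+)$, and put $t=\eta_kL/3\ge0$.

If $|y|\le3\delta p$, then $p^+=p-\delta t$ and $|y^+|\ge t-|y|$. Thus
\[
\Psi(p^+,y^+)\ge\Psi(p,y)-2\delta|y|\ge\Psi(p,y)-6\delta^2p\ge(1-6\delta^2)\,\Psi(p,y).
\]
Otherwise, $p^+=p+2\delta t$ and $|y^+|\ge|y|-2t$, so $\Psi(p^+,y^+)\ge\Psi(p,y)$.

By induction, $\Psi(x_k)\ge(1-\frac1{2n})^nR\ge R/2$ for all $k\le n+1$. Since $\delta\le1$, we have $f\ge\frac L3(|y|+\delta p)\ge\frac L3\delta\Psi$. Hence $\Delta(x_k)\ge LR/(6\sqrt{12n})\ge LR/(21\sqrt n)$.\qed

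\subsection{Proof of Theorem~\ref{thm:lower}}

For $d\le n$, the upper bound is \eqref{eq:tuned}. For $d>n$, it follows from the classical bound $LR/\sqrt n$ for the averaged stochastic subgradient method \cite{NY}.

For the lower bound we use the standard argument of unobserved coordinates from learning theory \cite{EHKV}. Let $m=\min\{d,n\}$, $\cX=\bbR^d$ and $\bar x=0$. Draw the first $m$ coordinates of $x_\star$ independently and uniformly from $\{\pm R/\sqrt m\}$, and set the others to zero. Let $\xi=i$ with probability $1/(2n)$ for each $1\le i\le m$, and let $\xi=0$ otherwise. Define
\[
f_0=0,\qquad f_i(x)=L\,|x^{(i)}-x_\star^{(i)}|,
\]
where superscripts denote coordinates. The oracle returns the subgradient of least norm. Both assumptions hold, and $\norm{\bar x-x_\star}=R$.

Fix an algorithm with output $\hat x$, and fix $i\le m$. With probability $(1-\frac1{2n})^n\ge\frac12$, the index $i$ does not occur among $\xi_1,\dots,\xi_n$. Given this event, $x_\star^{(i)}$ is still uniform and is independent of $\hat x$. The conditional mean of $|\hat x^{(i)}-x_\star^{(i)}|$ is then at least $R/\sqrt m$. Summing over $i$,
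\[
\E\,\Delta(\hat x)\ge m\cdot\frac{L}{2n}\cdot\frac12\cdot\frac R{\sqrt m}=\frac{LR\sqrt m}{4n}.
\]
Some value of $x_\star$ gives at least this average error.\qed

\section{Conclusions}

Once the number of queries exceeds the dimension by a polylogarithmic factor, the rate $1/\sqrt n$ is no longer a barrier for methods with linear memory. Stepsizes cannot take sGM past it, but momentum with randomized multipliers reaches $\sqrt d\log n/n$.

Three questions remain open. We do not know whether the logarithm can be removed, or whether a deterministic linear-memory method can achieve a comparable rate. We also do not know whether, for exact oracles and $\kappa$ polynomial in $d$, linear memory allows polynomially fewer than $\sqrt d\,\kappa$ queries.

\appendix
\section{Remaining Proofs for Section~\ref{sec:upper}}\label{app}

\subsection{Proof of Lemma~\ref{lem:step}}

We use the bounds $e^{-|u|}\le\sech u\le2e^{-|u|}$.

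\paragraph{The multiplier.}
We first show that $|V'|\le4\sqrt\ell$. We have $|\psi'(u)|\le|u|e^{-u^2/2}+\frac1n\sech u$. For $|u|\le4\sqrt\ell$, this is at most $4\sqrt\ell\,\psi(u)$. For $|u|\ge4\sqrt\ell$, we have $(|u|-2)^2/2\ge\ell$. Using $|u|\le e^{|u|-1}$ and $e^{1-\ell}=1/n$, we get
\[
|u|e^{-u^2/2}\le e^{-|u|}\,e^{1-(|u|-2)^2/2}\le\tfrac1n\sech u,
\]
so that $|\psi'(u)|\le2\psi(u)$. This proves the claim, and hence $a|V'|\le1/2$.

The function $H(t)=t+V(u-at)-V(u)$ has $H(0)=0$ and $H'(t)=1-aV'(u-at)\in[\frac12,\frac32]$. So $H(\theta)=\zeta$ has a unique solution, which lies in $[\frac23\zeta,2\zeta]$. For $t\ge0$,
\begin{equation}\label{eq:tail}
\Prob(\theta>t)=e^{-H(t)}=e^{-t}\,\frac{\psi(u-at)}{\psi(u)}.
\end{equation}

\paragraph{Proof of \ref{it:volume}.}
The density of $\theta$ is $H'(t)e^{-H(t)}$, and $e^{V(u-at)-V(u)}e^{-H(t)}=e^{-t}$. The left-hand side of \ref{it:volume} therefore equals
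\[
\int_0^\infty e^{-t}\int_\bbR\big(1-aV'(u-at)\big)\phi(u-at)\,du\,dt.
\]
By translation invariance, the inner integral equals the right-hand side of \ref{it:volume} for every $t$.

\paragraph{Proof of \ref{it:energy}.}
Let $W(u)=u^2/2-V(u)$. We must show that $aW'(u)+\E[W(u^+)-W(u)]\le1/(16n)$. Put $J=W'\psi=u\psi+\psi'$. The Gaussian part of $\psi$ cancels in $J$, leaving
\[
J(u)=\tfrac1n(u-\tanh u)\sech u,\qquad J'(u)=\tfrac1n(2\tanh^2u-u\tanh u)\sech u.
\]
For $|u|\ge2$, we have $J'(u)\le0$. For $|u|\le2$, the inequality $u\tanh u\ge\tanh^2u$ gives $J'(u)\le\frac1n\sech u\le\frac2ne^{-|u|}\le\frac2ne^{-u^2/2}$. Thus $J'\le\frac2n\psi$ on $\bbR$.

Now use \eqref{eq:tail}, integrate by parts, and use \eqref{eq:tail} again:
\begin{align*}
aW'(u)+\E[W(u^+)-W(u)]
&=aW'(u)-a\int_0^\infty W'(u-at)\,\Prob(\theta>t)\,dt\\
&=\frac a{\psi(u)}\Big(J(u)-\int_0^\infty e^{-t}J(u-at)\,dt\Big)\\
&=\frac{a^2}{\psi(u)}\int_0^\infty e^{-t}J'(u-at)\,dt
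\ \le\ \frac{2a^2}{n}\,\E\theta.
\end{align*}
The integrals converge because $W'$ grows at most linearly, $\theta\le2\zeta$, and $J,J'$ are bounded. Since $\E\theta\le2$ and $a\le1/8$, the last expression is at most $1/(16n)$.\qed

\subsection{Proof of Lemma~\ref{lem:potential}}

Let $D_\xi(x)=f_\xi(x)+L\dist(x,\cX)-f_\xi(x_\star)$. This function is convex, it vanishes at $x_\star$, and $G(x,\xi)\in\partial D_\xi(x)$. By the two assumptions, $D_\xi(x)\ge f_\xi(\Pi_\cX(x))-f_\xi(x_\star)\ge0$. Hence
\begin{equation}\label{eq:sign}
\ip{G(x,\xi)}{x-x_\star}\ge D_\xi(x)\ge0.
\end{equation}
Also, $D=\E_\xi D_\xi$ and $\E_\xi G(x,\xi)\in\partial D(x)$.

\paragraph{Between queries.}
The map $t\mapsto D(x(t))$ is Lipschitz. Let $s$ be a point where it is differentiable, and let $v\in\partial D(x(s))$. The function $t\mapsto D(x(t))-\ip v{x(t)}$ is minimized at $t=s$, so $\frac d{ds}D(x(s))=\ip v{\dot x(s)}$. We take $v=\E_\xi G(x(s),\xi)$ and use $\eta\ip G{z-x}=\sigma^2au$. For almost every $s$,
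\begin{equation}\label{eq:drift}
\frac{d\Phi_s}{ds}=\frac\eta2D(x)+\eta\,\E_\xi\ip{G}{z-x}=\frac\eta2D(x)+\sigma^2\,\E_\xi[au].
\end{equation}

\paragraph{At a query.}
The point $x$ does not move, and $z$ becomes $z-\eta\theta G$. Writing $z-x_\star=(x-x_\star)+(z-x)$, the jump of $\Phi$ is
\[
-\eta\theta\ip G{z-x_\star}+\frac{\eta^2\theta^2}2\norm G^2=-\eta\theta\ip G{x-x_\star}+\frac{\sigma^2}2\big[(u^+)^2-u^2\big].
\]
By \eqref{eq:sign} and $\theta\ge\frac23\zeta$, its mean over $(\xi,\zeta)$ is at most
\begin{equation}\label{eq:jump}
-\frac{2\eta}3D(x)+\frac{\sigma^2}2\,\E_{\xi,\zeta}\big[(u^+)^2-u^2\big].
\end{equation}

\paragraph{Summing.}
Queries arrive at rate one, with independent marks $(\xi_k,\zeta_k)$. By the compensation formula for Poisson processes, the expected sum of the jumps in $(r,s]$ is the expected time integral of the mean jump from the current state. We add \eqref{eq:drift} and \eqref{eq:jump}, drop the term $-\frac\eta6D\le0$, and apply Lemma~\ref{lem:step}\ref{it:energy} for each $\xi$:
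\[
\E[\Phi_s-\Phi_r]\le\sigma^2\,\E\int_r^s\Big(b(Y(t))+\E_{\xi,\zeta}\big[V(u^+)-V(u)\big]+\frac1{16n}\Big)dt.
\]
Here $u$ and $u^+$ are computed from the state $Y(t)$. By the same compensation formula, the first two terms contribute exactly $\sigma^2\,\E[\Sigma_s-\Sigma_r]$.\qed

\subsection{Proof of Lemma~\ref{lem:volume}}

Put $q=1-b$, which takes values in $[\frac12,\frac32]$. All test functions below are nonnegative and Borel.

\paragraph{One query.}
Define
\[
(\cK\phi)(x,z)=\E_{\xi,\zeta}\big[e^{V(u^+)-V(u)}\,\phi(x,z-\eta\theta G)\big].
\]
Fix $x$ and $\xi$ with $G=G(x,\xi)\ne0$, and write $z=x+z_\perp+\sigma u\,G/\norm G$ with $z_\perp\perp G$. The step leaves $z_\perp$ unchanged and replaces $u$ by $u^+$. The number $a$ does not depend on $z$. Applying Lemma~\ref{lem:step}\ref{it:volume} on each line parallel to $G$ gives
\[
\int\E_\zeta\big[e^{V(u^+)-V(u)}\phi(x,z-\eta\theta G)\big]\,dz=\int\big(1-aV'(u)\big)\phi(x,z)\,dz.
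\]
This also holds when $G=0$, since then $a=0$. Integrating over $\xi$ and $x$, we obtain
\begin{equation}\label{eq:K}
\lambda(\cK\phi)=\lambda(q\phi).
\end{equation}

\paragraph{An interval without queries.}
If $(t,s]$ contains no query, the state moves by the linear map $S_{t,s}(x,z)=(z+(t/s)^2(x-z),\,z)$. Its determinant is $(t/s)^{2d}$. This event has probability $e^{-(s-t)}$, and on it $\Sigma$ increases by the integral of $b$. We therefore define
\[
(\cP_{t,s}\phi)(y)=\exp\Big(-\int_t^sq(S_{t,v}\,y)\,dv\Big)\,\phi(S_{t,s}\,y).
\]

\paragraph{Induction on the number of queries.}
For $s\ge r$, let $\mu_s^j(\phi)$ be the expectation of $e^{\Sigma_s}\phi(Y(s))$ restricted to the event that $(r,s]$ contains fewer than $j$ queries. Then $\mu_s^0=0$. Splitting according to the time $t$ of the last query, if there is one, gives
\[
\mu_s^{j+1}(\phi)=\mu_r(\cP_{r,s}\phi)+\int_r^s\mu_t^j(\cK\cP_{t,s}\phi)\,dt.
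\]
Suppose that $\mu_t^j\le Ct^{2d}\lambda$ for all $t\in[r,T]$. By \eqref{eq:K} and the hypothesis on $\mu_r$,
\[
\mu_s^{j+1}(\phi)\le Cr^{2d}\lambda(\cP_{r,s}\phi)+C\int_r^st^{2d}\,\lambda(q\,\cP_{t,s}\phi)\,dt.
\]
In each term, change variables to the state $y$ at time $s$, and write $q_t(y)=q(S_{t,s}^{-1}y)$. The right-hand side becomes
\[
Cs^{2d}\int\phi(y)\Big[e^{-\int_r^sq_v(y)dv}+\int_r^sq_t(y)\,e^{-\int_t^sq_v(y)dv}\,dt\Big]dy.
\]
The inner integrand is, for almost every $t$, the derivative of the Lipschitz function $t\mapsto e^{-\int_t^sq_v(y)dv}$. So the bracket equals one, and $\mu_s^{j+1}\le Cs^{2d}\lambda$. Letting $j\to\infty$ proves the lemma by monotone convergence.\qed

\section{Proof of Theorem~\ref{thm:memory}}

Take $n=\lceil C_0\sqrt d\,\kappa\log(d\kappa)\rceil$ for a large universal constant $C_0$, so that in particular $n\ge40$. Choose $\eta$ as in \eqref{eq:tuned}. We first insert roundings into the unconditioned process of Section~\ref{sec:upper}, and then simulate the rounded process with few bits.

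\paragraph{The rounded process.}
Let $m=5n^2$ and $t_j=1+j/(10n)$ for $0\le j\le m$, so that $t_0=1$ and $t_m=T$. Partition $\bbR^{2d}$ into a grid of cubes of side
\[
h=\frac{\sigma}{(m+1)\,T\sqrt d}.
\]
At each time $t_j$, replace the state $(x,z)$ by a fresh uniform point of its cube, and leave $\Sigma$ unchanged. One rounding moves each of $x$ and $z$ by at most $h\sqrt d$. These displacements sum to at most $\sigma/T$.

\paragraph{Its error.}
Lemmas~\ref{lem:potential} and~\ref{lem:volume} hold between consecutive roundings, with the same proofs. A rounding replaces the density of $\mu_{t_j}$ by its average over each cube, which preserves any constant upper bound. Hence $\mu_s\le(2\pi\sigma^2)^{-d}s^{2d}\lambda$ still holds for all $s$.

Let $Q$ be the supremum of $\E\Phi_s$, now including the values just before each rounding. Two estimates in the proof of Theorem~\ref{thm:upper} change.

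First, one rounding increases $\E\Phi$ by at most $h\sqrt d\,(\eta LT+\sqrt{2Q})+h^2d/2$. All roundings together thus add at most $\sigma^2+\sigma\sqrt{2Q}$.

Second, $x(s)$ is within distance $\sigma$ of the right-hand side of \eqref{eq:average}, because the flow contracts earlier displacements of $x$. Thus $\E\norm{x(s)-x_\star}^2\le(\sqrt{2Q}+\sigma)^2$.

Consequently \eqref{eq:Q} holds with an extra term of at most $2\sigma^2+2\sigma\sqrt{2Q}\le Q/4+10\sigma^2$ on its right-hand side. It follows that $Q\lesssim R^2+\sigma^2d\ell$, and so
\[
\E\,\Delta\big(\Pi_\cX(x(T))\big)\lesssim LR\,\frac{\sqrt d\,\log(en)}n.
\]
For $C_0$ large enough, this expectation is at most $\epsilon/10$. The error then exceeds $\epsilon$ with probability at most $1/10$.

\paragraph{Three unlikely events.}
The algorithm stops and returns $\bar x$ as soon as one of the following occurs.
\begin{enumerate}[label=(\alph*)]
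\item There are more than $n$ query times. By Chebyshev's inequality, this has probability at most $2/n\le1/20$.
\item Some interval $(t_j,t_{j+1}]$ contains two query times. This has probability at most $m(10n)^{-2}/2=1/40$.
\item One of $\norm{x(s)-\bar x}$ and $\norm{z(s)-\bar x}$ exceeds $B=20\sigma(2\sqrt d+n+2)$. Both are always at most
\[
\norm{x_0-\bar x}+\norm{z_0-\bar x}+4\eta L\sum_{k\le N}\zeta_k+2\sigma,
\]
whose mean is at most $B/20$. So this event has probability at most $1/20$.
\end{enumerate}
The total failure probability is at most $\frac1{10}+\frac1{20}+\frac1{40}+\frac1{20}<\frac13$.

\paragraph{Simulation.}
Between rounds, the algorithm stores the number of queries made, the index $j$ of the first rounding time after the last query, and the cube containing the state at time $t_j$. Given these data, the future of the rounded process is independent of its past.

In the next round, the seed supplies a uniform point of the stored cube, the Poisson points after $t_j$, the later roundings and the next variable $\zeta$. In the first round it also supplies the Gaussian initial state. The algorithm follows the process to the next query time, makes the query, applies \eqref{eq:z}, and continues to the following rounding time. It then stores the new data. If time $T$ is reached before another query, it outputs $\Pi_\cX(x(T))$.

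Outside the events (a)--(c), this reproduces the rounded process exactly. Each of the $2d$ coordinates of the stored cube takes $O(B/h)$ values, and $B/h$ is polynomial in $n$ and $d$. The memory is therefore $O(d\log(nd))=O(d\log(d\kappa))$ bits, and at most $n$ queries are made.\qed

\end{document}
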